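\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Fibrations of a very general hypersurface by curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\text{\bf C}}
\def\Q{\text{\bf Q}}
\def\F{\text{\bf F}}
\def\P{\text{\bf P}}
\def\qed{\ QED \vspace{.1in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\maketitle

We find the order of growth of the fibering genus and the fibering
gonality of a very general complex hypersurface of degree $d$. These are
the smallest genus and the smallest gonality of the general fiber of a
rational fibration by curves. We show that they are at least
$$\Big(\frac{1}{8}-o(1)\Big)d^2 \qquad\text{and}\qquad
\Big(\frac{1}{\sqrt 8}-o(1)\Big)d,$$
uniformly in the dimension (Corollary \ref{growth}). Plane sections give
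the upper bounds $d^2/2$ and $d$. We also show that a very general
hypersurface of degree at least 12, of any dimension, is not birational to
a fibration by rational, elliptic or hyperelliptic curves
(Corollary \ref{twelve}).

When $d$ is much larger than the dimension $n$, such bounds follow from
the positivity of the canonical bundle. The difficulty lies with Fano
hypersurfaces, which are covered by rational curves. Koll\'ar excluded
conic bundles for $d\geq 3\lceil (n+3)/4\rceil$ by reduction to positive
characteristic \cite{Kollar}. Chen and Stapleton extended his method to
maps of low degree onto ruled varieties \cite{CS}, and Fiammengo recently
sharpened both results \cite{Fiammengo}. The work closest to ours is that
of Chen, Church, Ji, and Stapleton, who proved that the fibering genus of
Fano hypersurfaces is unbounded \cite{CCJS}. They asked whether fibrations
of low gonality can also be obstructed \cite[Question 1.1]{CCJS}. Theorem
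\ref{main} answers that question.

All these earlier results rely on differential forms in characteristic
$p$, and they need $d$ to be at least a fixed fraction of $n$. For stable
irrationality, bounds independent of $n$ were recently found by Hotchkiss
in degree at least 5 \cite{Hotchkiss} and by B\"ohning, von Bothmer,
Pirutka, and Zhang in degree 4 \cite{BBPZ}. But stable irrationality says
nothing about the fibering genus, since it already occurs for conic
bundles.

The proof uses two specializations. The first stays in characteristic
zero. It takes the hypersurface to a family of diagonal hypersurfaces of
prime degree $p$ over an intersection of many quadrics. The base is of
general type, and so curves of small genus or gonality must lie in the
fibers. The second specialization is to characteristic $p$. There the
diagonal form has only one isotropic line over the function field of the
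family, and this forces the generic curve to be geometrically non-reduced.
Such a curve has genus at least that of a plane curve of degree $p$. We do
not find the best constants; section \ref{questions} describes what
remains open.

\section{Inseparable function fields}
\label{insep}

This section contains the two facts in positive characteristic that we
need. Throughout the paper $p$ is an odd prime, and we write
$$g_p=(p-1)(p-2)/2.$$
By a {\it function field in one variable }$E/l$ we mean a finitely
generated extension of transcendence degree 1 such that $l$ is
algebraically closed in $E$. Its genus is $\dim_l H^1(C,O_C)$, where $C$
is the regular projective curve over $l$ with function field $E$.

The first lemma refines Tate's theorem on genus change \cite{Tate}. It is
a one-dimensional form of the results of Ji and Waldron on geometrically
non-reduced varieties \cite{JW}, and we give a direct proof.

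\begin{lemma}
\label{genus}
Let $E/l$ be a function field in one variable, of characteristic $p$ and
genus $g$. If $E$ is not separable over $l$, then $g\geq g_p$.
\end{lemma}

{\bf Proof. }
There is a chain $l=l_0\subset\cdots\subset l_N$ of purely inseparable
extensions of degree $p$ such that $E\otimes_l l_N$ is not reduced. Let
$i<N$ be the largest index such that $E_i=E\otimes_l l_i$ is a field in
which $l_i$ is algebraically closed. The regular curve of $E_i/l_i$ is the
normalization of $C\otimes_l l_i$, so its genus is at most $g$. We may
therefore assume that $i=0$.

Write $l_1=l(\beta)$. Then $E'=E\otimes_l l_1=E(\beta)$ is a field, since
$l$ is algebraically closed in $E$. By the choice of $i$, the algebraic
closure $l'$ of $l$ in $E'$ is larger than $l_1$. The $p$th power of an
element of $l'$ lies in $E\cap l'=l$. Hence $r=[l':l]$ is a power of $p$,
and $r\geq p^2$.

Let $\delta$ be the $E$-derivation of $E'$ with $\delta\beta=1$. It does
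not preserve $l'$. Indeed, suppose that it does, and take
$\alpha=\sum_{i\leq j}c_i\beta^i$ in $l'$, with $c_i\in E$ and $j<p$. Then
$j!\,c_j=\delta^j\alpha$ lies in $E\cap l'=l$. By induction on $j$ we get
$\alpha\in l_1$, which contradicts $l'\neq l_1$. So we can fix
$\alpha\in l'$ such that $\delta\alpha$ is a nonconstant function on the
regular projective curve $C'$ of $E'$.

The map $C'\to C$ is finite, flat, and purely inseparable of degree $p$.
Let $A\subset A'$ be the local rings at a closed point. Then
$A'=A[\theta]$, where $\theta$ is either a uniformizer or a lift of a
generator of the residue field extension. The $E$-derivation $\partial$
with $\partial\theta=1$ preserves $A'$, and
$\delta=(\partial\beta)^{-1}\partial$. Let $M$ be the matrix over $A$
which expresses $1,\beta,\ldots,\beta^{p-1}$ in the basis
$1,\theta,\ldots,\theta^{p-1}$. For any $u\in E'$, the Wronskian of
$1,u,\ldots,u^{p-1}$ with respect to $\partial$ is
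$(\partial u)^{p(p-1)/2}\prod_{i<p}i!$. Comparing $u=\beta$ with
$u=\theta$ gives $\det M=(\partial\beta)^{p(p-1)/2}$. Therefore
$$\dim_l A'/A[\beta]=\frac1p\dim_l A'/(\det M)
=\frac{p-1}{2}\dim_l A'/(\partial\beta).$$

Apply this at a pole of $\delta\alpha=\partial\alpha/\partial\beta$. There
$\partial\beta$ is not a unit, and so $A'/(\partial\beta)$ is a nonzero
vector space over $l'$. Computing Euler characteristics over $l$, we
obtain
$$r\geq\chi(O_{C'})\geq\chi(O_C\otimes_l l_1)+\frac{p-1}{2}\,r
=p(1-g)+\frac{p-1}{2}\,r.$$
Thus $2g-2\geq r(p-3)/p\geq p(p-3)$, which says that $g\geq g_p$.
\qed

We now construct a field with many inseparable subfields. Let $k$ be an
algebraically closed field of characteristic $p$, and let $F_0$ be a
finitely generated extension of $k$ with separating transcendence basis
$x_1,\ldots,x_{s+1}$. Let $a_1,\ldots,a_m$ be distinct monomials of degree
at most 2 in $x_1,\ldots,x_s$. Put
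\begin{equation}
\label{phi}
\Phi=x_{s+1}+a_1z_1^p+\cdots+a_mz_m^p.
\end{equation}
The equation $\Phi=0$ has the form $z_1^p=c$, with $c$ in
$F_0(z_2,\ldots,z_m)$. Since $\partial c/\partial x_{s+1}\neq 0$, the
element $c$ is not a $p$th power. So $F_0[z_1,\ldots,z_m]/(\Phi)$ is a
domain. Its fraction field $E_0$ has transcendence degree $s+m$ over $k$.

\begin{lemma}
\label{unique}
Let $E$ be a finite separable extension of $E_0$, and let $l$ be a
subfield of $E$ containing $F_0$. If $E$ is separable over $l$, then $l$
contains $E_0$.
\end{lemma}

The point is that the form $\langle x_{s+1},a_1,\ldots,a_m\rangle$ of
degree $p$ has first Witt index 1. Totaro used that condition on quadrics,
together with Abhyankar's lemma, to control birational maps
\cite{Totaroaut}. The argument below, by uniqueness of the isotropic line,
is the one used to prove non-ruledness for quasilinear quadrics
\cite{Totarotwo} and for quasilinear hypersurfaces of degree $p$
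\cite{Scully}.

{\bf Proof. }
By (\ref{phi}), $x_{s+1}$ lies in $k(x_1,\ldots,x_s,z_1,\ldots,z_m)$. So
$E$ is separable and algebraic over that field, and its $s+m$ generators
form a separating transcendence basis of $E$. They are therefore a
$p$-basis. Since $p>2$, the monomials $a_1,\ldots,a_m$ are linearly
independent over $E^p$. Consequently $\Phi=0$ is, up to a scalar, the only
linear relation over $E^p$ among $x_{s+1},a_1,\ldots,a_m$.

These $m+1$ elements belong to $l$. If $E/l$ is separable, then $l$ and
$E^p$ are linearly disjoint over $l^p$, and so there is already a relation
over $l^p$. By uniqueness, each $z_j^p$ lies in $l^p$. Hence each $z_j$
lies in $l$.
\qed

\section{Lower bounds for genus and gonality}
\label{bounds}

We first collect three known facts about families of curves, and then
prove the main theorem.

A {\it fibration by curves }of a complex variety $V$ of dimension $n$ is a
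dominant rational map $V\dashrightarrow B$ with irreducible general fiber,
where $\dim B=n-1$. Its genus and gonality are those of the smooth
projective model of the general fiber. The fibration amounts to a function
field in one variable $\C(V)/\C(B)$. In characteristic zero, the gonality
of a function field $E/l$ will always mean the gonality of its curve over
the algebraic closure of $l$. We will use that the genus and gonality of a
curve in characteristic zero are at least those of any curve that it
dominates.

\begin{lemma}
\label{canonical}
Let $Y$ be a smooth complex projective variety with $K_Y=O(e)$, where
$O(1)$ is very ample and $e\geq 0$. Let $V\dashrightarrow Y$ be a dominant
rational map. If a fibration of $V$ by curves has a general fiber which is
not contracted in $Y$, then its genus is at least $(e+1)(e+2)/2$ and its
gonality is at least $e+2$.
\end{lemma}

{\bf Proof. }
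The images of the fibers cover $Y$. From their normalizations we can
choose a smooth family of curves whose total space maps dominantly and
generically finitely to $Y$. Let $h$ be the genus of these curves and $b$
their degree. The ramification formula gives $2h-2\geq eb$, and projection
to a plane gives $2h-2\leq b(b-3)$. So $b\geq e+3$, and
$2h-2\geq e(e+3)$. For the gonality, we use \cite[Theorem 1.10]{BDELU}: if
$K_Y$ is $e$-very ample, as it is here, then the general curve of a
covering family has gonality at least $e+2$.
\qed

Part (1) of the next lemma is a case of Mathieu's genus inequality
\cite{Mathieu}; see also \cite[section 3]{CCJS}. Bars denote residue
fields.

\begin{lemma}
\label{special}
Let $E/L$ be a function field in one variable of characteristic zero. Let
$w$ be a discrete valuation of $E$, nontrivial on $L$, such that
$\overline{E}$ is transcendental over $\overline{L}$. Let $l$ be the
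algebraic closure of $\overline{L}$ in $\overline{E}$.

(1) The genus of $\overline{E}/l$ is at most that of $E/L$.

(2) If $\overline{E}$ has characteristic zero, the same is true of the
gonality.
\end{lemma}

{\bf Proof. }
(1) Let $g$ and $\bar g$ be the genera of $E/L$ and $\overline{E}/l$. We
may assume that $\bar g\geq 1$. The valuation ring $R$ of $L$ is
excellent, as $L$ has characteristic zero. Choose a unit of $w$ whose
residue is transcendental over $\overline{L}$, take it as the coordinate
on $\P^1_R$, and normalize $\P^1_R$ in $E$. After resolving singularities,
we have a regular projective model of $E$ over $R$ on which $w$ is given
by a component $\Gamma$ of the special fiber.

An exceptional curve is a projective line over a field, so contracting
exceptional curves never removes $\Gamma$. Thus we can take the model to
be relatively minimal. By Castelnuovo's criterion, its canonical divisor
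$K$ then has nonnegative degree on every other component of the special
fiber \cite[section 9.3]{Liu}. Computing over $\overline{L}$, we have
$$K\cdot\Gamma=-2\chi(O_\Gamma)-\Gamma^2\geq -2\chi(O_\Gamma)
\geq [l:\overline{L}](2\bar g-2)\geq 0.$$
The degree of $K$ on the whole special fiber is $2g-2$. So
$2g-2\geq 2\bar g-2$.

(2) Let $\gamma$ be the gonality of $E/L$. For some finite extension $L'$
of $L$, the field $E'=E\otimes_L L'$ has degree $\gamma$ over a subfield
$L'(\varphi)$. Extend $w$ to $E'$. The residue field of $L'(\varphi)$ is
transcendental over that of $L'$. The ruled residue theorem \cite{Ohm},
which for discrete valuations is a form of Abhyankar's lemma
\cite{Abhyankar}, says that such a residue field is a rational function
field over a finite extension of $\overline{L'}$. The field
$\overline{E'}$ has degree at most $\gamma$ over it. So the curve of
$\overline{E'}$ has gonality at most $\gamma$, and it dominates the curve
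of $\overline{E}$.
\qed

A pencil that computes the gonality need not be defined over the ground
field. The following standard substitute is enough for us; compare
\cite[section 2]{Poonen}.

\begin{lemma}
\label{tower}
Let $E/l$ be a function field in one variable, of characteristic zero and
gonality $\gamma$. Then there is a field $l\subset E'\subset E$ such that
$[E:E']\leq\gamma$ and $E'/l$ has genus at most $(\gamma-1)^2$.
\end{lemma}

{\bf Proof. }
Let $l^a$ be an algebraic closure of $l$, and let $M$ be the subfield of
$E\otimes_l l^a$ generated over $l^a$ by all functions of degree $\gamma$.
It is stable under the Galois group, so $M=E'\otimes_l l^a$ for a subfield
$E'$ with $[E:E']\leq\gamma$.

Finitely many functions $\varphi_1,\varphi_2,\ldots$ of degree $\gamma$
generate $M$. In $M_j=l^a(\varphi_1,\ldots,\varphi_j)$, the functions
$\varphi_1,\ldots,\varphi_j$ all have the same degree $c_j\leq\gamma$. We
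show by induction that $M_j$ has genus at most $(c_j-1)^2$. This is clear
for $j=1$. Put $c=c_j$ and $a=[M_{j+1}:M_j]$, so that $c_{j+1}=ac$.
Castelnuovo's inequality \cite[Theorem 3.11.3]{Stichtenoth}, applied to
the subfields $M_j$ and $l^a(\varphi_{j+1})$, bounds the genus of
$M_{j+1}$ by
$$a(c-1)^2+(a-1)(ac-1).$$
This is at most $a(c-1)(ac-1)+(a-1)(ac-1)=(ac-1)^2$.
\qed

We come to the main result. We call a complex hypersurface {\it very
general }if it has an equation whose coefficients are algebraically
independent over $\Q$. The case of most interest is $V=X$.

\begin{theorem}
\label{main}
Let $X\subset\P^{n+1}$ be a very general complex hypersurface of degree
$d$, with $n\geq 2$. Let $p$ be an odd prime with $d\geq 2p+2$. Assume
that $n\geq 2p$ (which holds if $X$ is Fano) or that
$d\geq 2p+\sqrt{8p}$. Let $V\dashrightarrow X$ be a dominant rational map
of finite degree prime to $p$. Then the genus $g$ and gonality $\gamma$ of
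any fibration of $V$ by curves satisfy
$$g\geq\frac{(p-1)(p-2)}{2}\qquad\text{and}\qquad
\gamma\geq 1+\sqrt{\frac{(p-1)(p-2)}{2}}.$$
\end{theorem}

The degeneration in the proof is that of Mori \cite{Mori}, which Koll\'ar
also used, except that we extract many roots at once. Families of diagonal
hypersurfaces over a rational base were used by Schreieder to bound
torsion orders \cite{Schreieder}.

{\bf Proof. }
Call a fibration, or a function field in one variable, {\it small }if
$g<g_p$ or $(\gamma-1)^2<g_p$. We have to show that $V$ has no small
fibration. Note that $(p-2)^2\geq g_p$. So in Lemma \ref{canonical}, if
$e\geq p-3$, the fibers of a small fibration must be contracted in $Y$.

If $n\leq d-p+1$, then $K_X=O(e)$ with $e\geq p-3$, and we are done. We
may therefore assume that $n>d-p$. Then $n\geq 2p$ or $n>p+\sqrt{8p}$.

{\it Step 1: the special varieties. }
Put $s=\lfloor (n-p+1)/2\rfloor$ and $m=n-s$, so that $m-s$ is $p-1$ or
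$p$. We have $s(s+1)/2+1\geq p$. Indeed, if $n\geq 2p$, then
$s(s+1)/2+1\geq 2s-1\geq p$; and if $n>p+\sqrt{8p}$, then $s>\sqrt{2p}$.
It follows that
$$\binom{s+2}{2}\geq s+p\geq m.$$
So we can choose distinct monomials $a_1,\ldots,a_m$ of degree at most 2
in $x_1,\ldots,x_s$. Define $\Phi$ by (\ref{phi}), now with integer
coefficients.

Let $k$ be an algebraic closure of $\F_p$, and let $W$ be its ring of Witt
vectors. We identify an algebraic closure of $W[1/p]$ with $\C$. Choose a
smooth complete intersection $Y_0$ of $m$ quadrics in $\P^{n+1}_k$. It has
dimension $s+1$. Choose affine coordinates $x_1,\ldots,x_{n+1}$ on a chart
which meets $Y_0$, ordered so that $x_1,\ldots,x_{s+1}$ is a separating
transcendence basis of $F_0=k(Y_0)$. This defines a field $E_0$ as in
section \ref{insep}.

Lift the equations of $Y_0$ to quadratic polynomials $G_1,\ldots,G_m$ over
$W$. They define a smooth projective scheme over $W$, and hence a smooth
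complex variety $Y$, with
$$K_Y=O(2m-n-2),\qquad 2m-n-2=m-s-2\geq p-3.$$

Let $K$ be any finite extension of $W[1/p]$. The special fiber $Y_0$ gives
a discrete valuation of $K(Y)$ with residue field $F_0$. Take its Gauss
extension to $K(Y)(z_2,\ldots,z_m)$. The equation $\Phi=0$ reads
$z_1^p=c$, where $c$ is a unit whose residue is not a $p$th power. So
$\Phi$ is irreducible over $K(Y)$, and the fraction field of
$K(Y)[z]/(\Phi)$ has a discrete valuation with residue field $E_0$. Since
this holds for every $K$, the equation $\Phi=0$ defines a geometrically
integral variety $Z$ of dimension $n$ over a dense open subset of $Y$.

{\it Step 2: specialization from $X$ to $Z$. }
Consider the polynomial
$$f=a_1G_1^p+\cdots+a_mG_m^p+t^p(x_{s+1}+tH)$$
over $\C((t))$, where $H$ is a complex polynomial of degree $d$ in
$x_1,\ldots,x_{n+1}$. Since $d\geq 2p+2$, it has degree $d$. We choose $H$
so that the coefficients of $f$ are algebraically independent over $\Q$.
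Then some isomorphism from $\C$ to an algebraic closure of $\C((t))$
carries $X$ to the projective closure of $\{f=0\}$.

Suppose that the theorem fails. Then the map $V\dashrightarrow X$ and a
small fibration $V\dashrightarrow B$ are defined over a finite extension
$K$ of $\C((t))$. Let $R$ be the valuation ring of $K$, with uniformizer
$\pi$ and residue field $\C$. Put
$$A=R[x_1,\ldots,x_{n+1},z_1,\ldots,z_m]/
(G_1-tz_1,\ldots,G_m-tz_m,\ \Phi+tH).$$
Then $A[1/t]=K[x]/(f)$ and $A/\pi=\C[x,z]/(G_1,\ldots,G_m,\Phi)$.

Let $\mathfrak q$ be the kernel of $A\to\C(Z)$. Its preimage in $R[x,z]$
has height $m+2$, and $A$ is defined by $m+1$ equations. So
$A_{\mathfrak q}$ has dimension at least 1. Also
$A_{\mathfrak q}/\pi=\C(Z)$ is a field. Hence $A_{\mathfrak q}$ is a
discrete valuation ring, with fraction field $K(X)$ and residue field
$\C(Z)$.

The degree $[K(V):K(X)]$ is the sum, over the extensions of this
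valuation, of the ramification index times the residue degree. So there is
an extension to $K(V)$ whose residue field $E$ has degree prime to $p$
over $\C(Z)$. The transcendence degree of an extension of valued fields
bounds that of the residue extension. Applied to $K\subset K(B)\subset
K(V)$, this shows that the residue field of $K(B)$ has transcendence
degree exactly $n-1$ over $\C$. Let $l$ be its algebraic closure in $E$.
By Lemma \ref{special}, the function field $E/l$ is small.

By Lemma \ref{canonical}, the fibers of the fibration $E/l$ are contracted
in $Y$. That is, $\C(Y)\subset l$. Moreover, there is a field
$l\subset E'\subset E$ such that
\begin{equation}
\label{low}
[E:E']<p\qquad\text{and}\qquad\text{genus}(E'/l)<g_p.
\end{equation}
If $E/l$ has genus less than $g_p$, we take $E'=E$. Otherwise its gonality
$\gamma$ satisfies $(\gamma-1)^2<g_p$, so that $\gamma<p$, and we use
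Lemma \ref{tower}.

{\it Step 3: specialization to characteristic $p$. }
The fields $\C(Y)\subset l\subset E'\subset E$ and $\C(Z)\subset E$ come
from geometrically integral varieties and dominant rational maps over a
finite extension $K$ of $W[1/p]$. We now write $l$, $E'$, $E$ for their
function fields over $K$. The degrees and the genus in (\ref{low}) are
unchanged.

By Step 1, $K(Z)$ has a discrete valuation with residue field $E_0$. As
before, we extend it to $E$ so that $[\overline{E}:E_0]$ is prime to $p$.
Thus $\overline{E}$ is separable over $E_0$. It is also separable over
$\overline{E'}$, because $[\overline{E}:\overline{E'}]<p$. Let $l_0$ be
the algebraic closure of the residue field of $l$ in $\overline{E'}$. It
contains $F_0$, and the same count as in Step 2 shows that it has
transcendence degree $n-1$ over $k$.

By Lemma \ref{special}(1) and (\ref{low}), the genus of
$\overline{E'}/l_0$ is less than $g_p$. By Lemma \ref{genus},
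$\overline{E'}$ is separable over $l_0$, and hence so is $\overline{E}$.
Lemma \ref{unique} now gives $E_0\subset l_0$. This is impossible, since
$E_0$ has transcendence degree $n$ over $k$.
\qed

The freedom to choose $V$ reconciles the theorem with the many rational
curves on a Fano hypersurface. Suppose that an irreducible
$(n-1)$-parameter family of curves of genus less than $g_p$ covers $X$.
Taking $V$ to be its total space, we find that the number of curves of the
family through a general point is a multiple of $p$. For $V=X$, we get the
two statements of the introduction.

\begin{corollary}
\label{growth}
For every $\epsilon>0$ there is a number $d_0$ with the following
property. For all $d\geq d_0$ and all $n\geq 2$, the fibering genus $g$
and the fibering gonality $\gamma$ of a very general complex hypersurface
of degree $d$ and dimension $n$ satisfy
$$\Big(\frac18-\epsilon\Big)d^2\leq g\leq\frac{(d-1)(d-2)}{2},
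\qquad
\Big(\frac{1}{\sqrt8}-\epsilon\Big)d\leq\gamma\leq d-1.$$
\end{corollary}

{\bf Proof. }
Apply Theorem \ref{main} with the largest prime $p$ such that
$2p+\sqrt{8p}\leq d$. By the prime number theorem, $p/d$ tends to $1/2$.
For the upper bounds, project from a general line. The fibers are smooth
plane curves of degree $d$.
\qed

\begin{corollary}
\label{twelve}
Let $X$ be a very general complex hypersurface of degree at least 12 and
dimension $n\geq 2$. Then every fibration of $X$ by curves has genus and
gonality at least 3. If $n\geq 10$, the genus is at least 6 and the
gonality is at least 4.
\end{corollary}

{\bf Proof. }
For $n\geq 10$, take $p=5$ in Theorem \ref{main}. For $n\leq 9$, we have
$K_X=O(e)$ with $e\geq 1$, and Lemma \ref{canonical} applies.
\qed

\section{Are plane sections optimal?}
\label{questions}

Corollary \ref{growth} leaves a factor of 4 between the bounds for the
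genus, and a factor of $\sqrt 8$ for the gonality. We expect the upper
bounds to give the right constants.

\begin{conjecture}
\label{sharp}
As $d$ tends to infinity, the fibering genus of a very general complex
hypersurface of degree $d$ is asymptotic to $d^2/2$, and its fibering
gonality is asymptotic to $d$, uniformly in the dimension.
\end{conjecture}

Lemma \ref{canonical} proves this in the range $n=o(d)$. The exact values
do depend on the dimension. For $d\leq 2n-1$ the hypersurface contains a
line, and projection from that line gives a fibration by plane curves of
degree $d-1$. In particular, quartics of dimension at least 3 have
fibrations of genus at most 1. We do not know whether the degree 12 in
Corollary \ref{twelve} can be lowered to 5.

A better constant for the genus would need a different degeneration. The
variety $Z$ in the proof of Theorem \ref{main} is fibered by plane
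sections of its diagonal hypersurfaces, and these have genus exactly
$g_p$. The loss comes from the terms $G_j^p$, whose degree is $2p$. They
are also the reason that the result holds in every dimension: adding
quadrics makes the base $Y$ more positive without raising the degree of
$X$.

\end{document}
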